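\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathrm{Prob}}
\newcommand\calM{\mathcal{M}}
\newcommand\calF{\mathcal{F}}
\newcommand\calC{\mathcal{C}}
\newcommand\calP{\mathcal{P}}
\newcommand\off{\operatorname{off}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\tr{^{\mathrm T}}
\newcommand\mx[1]{\|#1\|_{\max}}
\newcommand\op[1]{\|#1\|_{\mathrm{op}}}
\title{Existence of designs with large blocks\\ and nearly minimum size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the divisibility conditions for a $2$-$(v,k,\lambda)$ design with
$k\le v/2$ are sufficient whenever $\lambda\ge k(\log v)^C$. When $k$ is
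proportional to $v$, this is within a polylogarithmic factor of Fisher's
inequality. For each fixed strength~$t$ we prove sufficiency when
$\lambda\ge k^t(\log v)^C$. It follows that the smallest $t$-design has
$v^{t+o(1)}$ blocks for almost every block size, where the known general
bound was $v^{O(t)}$. Repeated blocks are allowed. The proof starts with
randomly labelled blocks and removes their errors exactly, by switchings that
transpose labels.
\end{abstract}

\section{Introduction}

One of the oldest questions in combinatorics asks which parameters are possible
for a design.

Let $V$ be a set of $v$ points. A \textit{block} is a $k$-subset of $V$ and a
\textit{family} is a multiset of blocks. A \textit{$t$-$(v,k,\lambda)$ design}
is a family in which every $t$-set lies in exactly $\lambda$ blocks. Every
$j$-set with $j\le t$ then lies in
\[
  \lambda_j=\lambda\,(v-j)_{t-j}/(k-j)_{t-j}
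\]
blocks, where $(x)_i$ is the falling factorial. The parameters are
\textit{admissible} if $\lambda_0,\ldots,\lambda_t$ are integers. We write
$b=\lambda_0$ for the number of blocks. Since blocks can be replaced by their
complements, we assume $2\le t\le k\le v/2$. Admissibility is known to suffice
in three general situations.

\begin{thm}\label{thm:known}
A design with admissible parameters exists in the following cases.
\begin{itemize}\itemsep=0pt
\item[1.] $v$ is sufficiently large in terms of $k$.
\item[2.] $\lambda$ is sufficiently large in terms of $v$.
\item[3.] $(cv/t)^{ct}\le b\le\binom vk-(cv/t)^{ct}$, where $c$ is a
 sufficiently large absolute constant.
\end{itemize}
\end{thm}
\begin{proof}
Case~1 is due to Wilson~\cite{W75} for $t=2$ and to Keevash~\cite{Keevash} in
general, with another proof by Glock, K\"uhn, Lo and Osthus~\cite{GKLO}.
Case~2 is due to Wilson~\cite{W73} and to Graver and Jurkat~\cite{GJ}.
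Case~3 was proved by Kuperberg, Lovett and Peled~\cite{KLP}, whose designs
have no repeated blocks.
\end{proof}

For large blocks, Theorem~\ref{thm:known} leaves a wide gap. Fisher's
inequality~\cite{Fisher} says that $b\ge v$, and its extension~\cite{RW} says
that $b\ge\binom v{\lfloor t/2\rfloor}$. Algebraic constructions give small
designs for special parameters, for example when $t=2$ and $v$ is a prime
power~\cite{W72}. For general $v$ and $k\approx v/3$, say, the best bound we
know of is the one in Case~3. The problem is to find how many blocks are really
needed. We prove the following.

\begin{thm}\label{thm:main}
For each $t\ge2$ there is a constant $C$ such that a design with admissible
parameters exists in the following cases.
\begin{enumerate}\itemsep=0pt
\item[(a)] $t=2$ and $\lambda\ge k(\log v)^C$.
\item[(b)] $\lambda\ge k^t(\log v)^C$.
\end{enumerate}
In both cases, with probability tending to $1$ as $v\to\infty$, a family of
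$\lfloor b-b/\log b\rfloor$ independent uniform blocks can be completed to such
a design.
\end{thm}

The last assertion shows that there are $\binom vk^{(1-o(1))b}$ designs with
labelled blocks. Both exponents of $k$ are best possible in the following sense.

\begin{cor}\label{cor:sharp}
\begin{enumerate}\itemsep=0pt
\item[(a)] For $t=2$, all admissible parameters with $b\ge2(v^2/k)(\log v)^C$
are realised. Infinitely many admissible parameters with $\lambda>k/5$ are not.
\item[(b)] For fixed $t$ and every $k$, the smallest $t$-design has
$O(v^t(\log v)^C)$ blocks. For all but $o(v)$ values of $k$, it has
$v^{t+o(1)}$ blocks.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), note that $b\le2\lambda v^2/k^2$. If $a\ge4$ is even, then
$(v,k,\lambda)=\bigl(4a^2,2a^2-a,\binom a2\bigr)$ is admissible with
$\lambda>k/5$, but $b=v/2$ violates Fisher's inequality.

For (b), every multiple of $(k)_t$ is an admissible value of $\lambda$, which
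gives the upper bound. Conversely, $b\,(k)_t=\lambda(v)_t$ implies
$b\ge(v)_t/\prod_{0\le i,j<t}\gcd(v-i,k-j)$. For fixed $\varepsilon>0$, the
divisor bound shows that only $v^{1-\varepsilon+o(1)}$ values of $k$ make one
of these factors exceed $v^\varepsilon$.
\end{proof}

Our method has parallels in the work of Hasheminezhad and McKay~\cite{HM} on
factorisations of $K_{m,n}$. They add one factor at a time, label it at random,
and control its overlap with the others by switchings that are products of
transpositions of labels. In their oblong case, they choose the neighbourhoods
on the larger side independently and require the sum to equal its mean. A
design is an event of that second kind. Local limit theorems for such events
appear in~\cite{KLP,Mont}, and for partial Hadamard matrices
in~\cite{dLL,Davis}, but they need many more blocks than we have. We use
label switchings instead, to steer the sum to its mean. A randomly labelled
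block is still uniform after its labels are transposed, so a large supply of
switchings can be hidden in a random family without changing the mean.

Section~\ref{s:null} writes an error as a combination of the octahedra
of~\cite{GJ,W73}. The passage to ever smaller sets there follows the spirit of
the integral designs in~\cite{Keevash} and the vortices in~\cite{GKLO}.
Part~(b) is proved in Section~\ref{s:general}, using switchings of decreasing
size in a way reminiscent of the differencing method~\cite{KK}. Part~(a) needs
each switching to make many corrections at once, and occupies
Sections~\ref{s:signs} and~\ref{s:two}.

\medskip
Throughout, $t$ is fixed and
\[
 p=k/v,\qquad \pi_j=(k)_j/(v)_j=\Theta(p^j),\qquad L=\log b,\qquad
 b_0=\lfloor b/L^2\rfloor .
\]
Put $M=\lambda/k$ in part~(a) and $M=\lambda/k^t$ in part~(b). By
Theorem~\ref{thm:known}(2) we may assume that $v$ is large. Since
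$v\le b\le Mv^{2t}$, increasing $C$ lets us assume that $M$ exceeds any
prescribed fixed power of $L$. We write $X\lesssim Y$ for $X\le L^{O(1)}Y$.
The exponent may depend on $t$ and on the exponents in the hypotheses, but
never on $C$.

An event holds \textit{with very high probability} (w.v.h.p.) if it fails with
probability $O(b^{-A})$ for every fixed $A$. We only intersect $b^{O(1)}$ such
events. If a variable of size $b^{O(1)}$ is altered where such an event fails,
its mean changes negligibly, and we omit these changes. The largest absolute
entry of an array is $\mx\cdot$ and the operator norm is $\op\cdot$. We will
repeatedly use the matrix Bernstein inequality~\cite[Thm.~1.6]{Tropp} in the
following form, which includes the scalar case.

\begin{lemma}\label{lem:bern}
Let $Z_1,Z_2,\ldots$ be finitely many independent random matrices with mean zero
and dimensions $b^{O(1)}$. Suppose that $\op{Z_i}\le R$, and that
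$\sum\E Z_iZ_i\tr$ and $\sum\E Z_i\tr Z_i$ have norm at most $\sigma^2$. Then
w.v.h.p.\ $\op{\sum Z_i}\le L\sigma+L^2R$.
\end{lemma}

\section{Null functions and transpositions}\label{s:null}

An \textit{edge} is an ordered pair of distinct points, also regarded as a
transposition. A \textit{matching} is a set of disjoint edges. An integer
function $E$ on the $u$-subsets of $A\subseteq V$ is \textit{null of order $u$}
if $\sum_{S\supseteq R}E(S)=0$ for every $R$ with $|R|<u$.

For a matching $T$ with $u$ edges, the \textit{octahedron} $[T]$ is the
following null function. If $S$ consists of one end of each edge of $T$, then
$[T](S)=(-1)^i$, where $i$ is the number of second ends in $S$. Otherwise
$[T](S)=0$. Every null function of order $u$ is an integer combination of
octahedra~\cite{GJ}. We need a version with few edges and small coefficients.

For a matching $\calM$ and a function $c$ on its $u$-subsets, put
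\[
  \varDelta_\calM c=\sum_Tc_T[T],\qquad
  (\varDelta_\calM^*E)_T=\sum_S[T](S)E(S).
\]
Then $\mx{\varDelta_\calM c}=\mx c$ and $\mx{\varDelta^*_\calM E}\le2^u\mx E$.
When $u=2$ we regard $E$ and $c$ as symmetric matrices with zero diagonal. Let
$\off(\cdot)$ set the diagonal of a matrix to zero, which at most doubles its
operator norm. If $H$ is the signed incidence matrix of $\calM$, then
$\op H=\sqrt2$, $\varDelta_\calM c=HcH\tr$ and
$\varDelta^*_\calM E=\off(H\tr EH)$.

In this section $u\le t$, and $a_0$ is a large constant depending on $t$.

\begin{lemma}\label{lem:reduce}
Let $|A|\ge a_0$ and let $E$ be null of order $u\ge1$ on $A$, with
$\mx E\le b^2$. Take $\lceil3L\rceil\lceil L^3\rceil$ independent uniform
maximal matchings $\calM_i$ of $A$. Then w.v.h.p.\ there are integer functions
$c_i$ such that
\[
 \Bigl\|E-\sum_i\varDelta_{\calM_i}c_i\Bigr\|_{\max}\lesssim1,\qquad
 \mx{c_i}\lesssim\mx E+1,
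\]
and, if $u=2$, $\op{c_i}\lesssim\op E+v$.
\end{lemma}
\begin{proof}
Fix a $u$-set $S$ and a uniform maximal matching $\calM$. With probability
$\rho\ge\frac12$, every point of $S$ is matched to a point outside $S$. In that
case $(\varDelta_\calM\varDelta^*_\calM E)(S)=\sum_{I\subseteq S}(-1)^{|I|}E(S_I)$,
where $S_I$ is obtained by replacing the points of $I$ by their partners.
Otherwise the value is~$0$. By nullity and inclusion--exclusion, the sum of $E$
over the sets that contain $S\setminus I$ and avoid $I$ is $(-1)^{|I|}E(S)$.
Therefore
\[
 \E\,\varDelta_\calM\varDelta^*_\calM E=\kappa E,\qquad
 \kappa=\rho\sum_{i=0}^u\binom ui\binom{|A|-u}i^{-1}\ge\tfrac12 .
\]
Take $q=\lceil L^3\rceil$ of the matchings, and let $c_i$ be
$\varDelta^*_{\calM_i}E/(q\kappa)$ rounded to the nearest integers. By
Lemma~\ref{lem:bern}, the null function $E'=E-\sum\varDelta_{\calM_i}c_i$
w.v.h.p.\ satisfies $\mx{E'}\le\frac12\mx E+q$, and
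$\op{E'}\le\frac12\op E+qv$ if $u=2$. Repeat this $\lceil3L\rceil$ times with
fresh matchings.
\end{proof}

\begin{lemma}\label{lem:graph}
For each $A$ and $u$ there is a random graph $G$ on $A$, of maximum degree
$\lesssim1$, with the following property. Any fixed null function $E$ of order
$u$ with $\mx E\le b^2$ is w.v.h.p.\ an integer combination of octahedra $[T]$,
$T\subseteq G$, with coefficients $\lesssim\mx E+1$.
\end{lemma}
\begin{proof}
We use induction on $u$, the case $u=0$ being trivial. If $|A|<a_0$, take the
complete graph and express a basis of the null functions in terms of octahedra.

Otherwise put the matchings of Lemma~\ref{lem:reduce} into $G$, so that we may
assume $\mx E\lesssim1$. Split $A$ into $A_1$ and $A'$ with
$|A_1|=\lfloor|A|/2\rfloor$. Join the $i$th point of $A_1$ to the points
$i,\ldots,i+2u-1$ of $A'$, numbered cyclically. We remove $A_1$ from the support
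of $E$ in stages $j=u,u-1,\ldots,1$.

At stage $j$, the function $E$ vanishes on sets with more than $j$ points in
$A_1$. Hence, for each $j$-set $R\subseteq A_1$, the function
$S'\mapsto E(R\cup S')$ is null of order $u-j$ on $A'$. Add to $G$ a fresh graph
on $A'$ given by the induction hypothesis. It w.v.h.p.\ expresses all of these
functions as combinations of octahedra $[T']$ with coefficients $\lesssim1$.
Extend each $T'$ to a matching $T$ by edges of $G$ from the points of $R$ to
$A'$. This is possible because each point of $R$ has $2u$ choices. Subtract the
corresponding multiples of $[T]$. Now $E$ vanishes on sets with at least $j$
points in $A_1$. Each $u$-set is in the support of $\lesssim1$ octahedra of $G$,
so we still have $\mx E\lesssim1$.

After these stages $E$ is a null function on $A'$, and we start again. There
are $O(L)$ repetitions. The bounds do not accumulate, since each repetition
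begins with Lemma~\ref{lem:reduce}.
\end{proof}

\begin{lemma}\label{lem:decomp}
For $1\le u\le t$ there is a random list of $\lesssim1$ maximal matchings
$\calM_i$ of $V$ with the following property. For any fixed null function $E$
of order $u$ with $\mx E\le b^2$, w.v.h.p.\ $E=\sum_i\varDelta_{\calM_i}c_i$,
where the $c_i$ are integer functions with $\mx{c_i}\lesssim\mx E+1$ and, if
$u=2$, $\op{c_i}\lesssim\op E+v$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:reduce}, and then apply Lemma~\ref{lem:graph} to the
remainder. The coefficients from the second step are $\lesssim1$, so it is
enough to cover all matchings of size $u$ in $G$ by $\lesssim1$ matchings.
Let $d\lesssim1$ bound the degrees of $G$. Keep each edge with probability
$1/(4ud)$, and discard any kept edge that meets another. Any $u$ disjoint edges
survive with probability at least $\frac12(4ud)^{-u}$, so
$\lceil L^2(4ud)^u\rceil$ trials suffice w.v.h.p. Extend each resulting matching
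to a maximal one.
\end{proof}

\section{The case of arbitrary strength}\label{s:general}

A \textit{profile} is a function $\tau$ on the sets of size at most $t$ such that
\[
 \sum_{x\notin S}\tau(S\cup\{x\})=(k-|S|)\,\tau(S)\qquad(|S|<t).
\]
A family $\calF$ has the profile $\calF(S)$ which counts its blocks containing
$S$. Our target is the integer profile $\tau^*(S)=\lambda_{|S|}$. If two integer
profiles agree on sets of size less than $u$, then their difference on $u$-sets
is null.

Call $\tau$ \textit{typical} if
$|\tau(S)-\tau(\emptyset)\pi_{|S|}|\lesssim\lambda_{|S|}^{1/2}$ for all $S$.
Sums and differences of typical profiles are typical. By Lemma~\ref{lem:bern},
a union of at most $b$ independent groups, each consisting of $O(1)$ uniformly
distributed blocks, is typical w.v.h.p.

A block \textit{splits} an edge if it contains exactly one end. Fix a maximal
matching $\calM$ of $V$ and a number $\alpha\le1/u$. A \textit{gadget of order
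$u$ and rate $\alpha$} is made as follows. Choose a uniform block $B$. Put each
edge of $\calM$ split by $B$, independently, into at most one of the sets
$F_1,\ldots,F_u$, with probability $\alpha$ for each. For $I\subseteq[u]$, let
$\sigma_I$ be the product of the transpositions in $\bigcup_{i\in I}F_i$. In
\textit{state} $\epsilon\in\{0,\pm1\}$, the gadget consists of
$1+(-1)^{|I|}\epsilon$ copies of $\sigma_IB$ for each $I$. All gadgets start in
state~$0$.

For $\delta\in\bigcup F_i$, let $z_\delta=1$ if $B$ contains the first end of
$\delta$ and $z_\delta=-1$ otherwise. Given the sets $F_i$ and the part of $B$
outside their edges, these signs are independent and uniform. In particular,
$(\sigma_IB,F_1,\ldots,F_u)$ has the same distribution for every $I$.

Switching to state $\epsilon$ adds $\epsilon g$ to the profile, where
$g(S)=\sum_I(-1)^{|I|}\mathbf1[S\subseteq\sigma_IB]$. This vanishes unless $S$
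meets an edge of every $F_i$, so it vanishes for $|S|<u$. Call $T$ a
\textit{transversal} if it consists of one edge from each $F_i$. On $u$-sets we
have $g=\varDelta_\calM w$, where $w_T=\prod_{\delta\in T}z_\delta$ for
transversals and $w_T=0$ otherwise. A given $u$-subset $T$ of $\calM$ is a
transversal with probability
\[
 \varpi=u!\,\alpha^u\,2^u(k)_u(v-k)_u/(v)_{2u}=\Theta((\alpha p)^u),
\]
and for any $j$-set $S$ we have
\begin{equation}\label{eq:joint}
 \Prob\bigl(T\text{ is a transversal and }g(S)\ne0\bigr)
 \le2^uu!\,\alpha^u\pi_j=O(\varpi p^{j-u}).
\end{equation}

\begin{lemma}\label{lem:corrector}
Assume the hypothesis of Theorem~\ref{thm:main}(b), and let $1\le u\le t$.
There is a random collection $\calC$ of gadgets, with at most $b_0$ blocks and
w.v.h.p.\ typical, with the following property. For any fixed null $E$ of order
$u$ with $\mx E\lesssim\lambda_u^{1/2}$, the states can w.v.h.p.\ be chosen so
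that the change of profile is zero on sets of size less than $u$, equals $E$ on
$u$-sets, and is typical.
\end{lemma}
\begin{proof}
Take the matchings of Lemma~\ref{lem:decomp}. For each of them, take batches of
$N=\lfloor b/L^{C_1}\rfloor$ independent gadgets of order $u$, with rates
$2^i/(uk)$ for $i=\lfloor\log_2k\rfloor,\ldots,1,0$, and a last batch with rate
$1/(uk)$. Choose the constant $C_1$ so that there are at most $b_0$ blocks. Put
$m=N/v^u$. Since $b\ge Mv^t$, the number $m$ exceeds any required power of $L$.

It is enough to realise $\varDelta_\calM c$ for one matching $\calM$, where $c$
is independent of the gadgets given the matchings, and
$\mx c\lesssim\lambda_u^{1/2}\lesssim(mk^u)^{1/2}$. We use the batches in order,
writing $c$ for the part still to be realised.

Consider a batch other than the last. Put $\ell=\alpha k$, so that
$N\varpi=\Theta(m\ell^u)$, and suppose that $\mx c\lesssim(m\ell^u)^{1/2}$. For
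each gadget define
\[
  f=\frac1{N\varpi}\sum_Tc_Tw_T .
\]
W.v.h.p.\ $|F_i|\lesssim\ell$ for all $i$. Applying Lemma~\ref{lem:bern} to the
signs in $F_1,\ldots,F_u$ in turn gives w.v.h.p.\
$|f|\lesssim\mx c\,\ell^{u/2}/(N\varpi)\lesssim m^{-1/2}$, and so $|f|\le1$.
Independently for each gadget, choose $\epsilon=\pm1$ with mean $f$, or
$\epsilon=0$ if $|f|>1$. Since $\E\,w_Tw_{T'}=0$ for $T\ne T'$, we have
$N\,\E\,\epsilon w_T=c_T$. By Lemma~\ref{lem:bern}, the new remainder is
w.v.h.p.\ $O(L^2(m\ell^u)^{1/2})$. This bound does not depend on the previous
one, and it is the hypothesis for the next batch.

Let $S$ be a $j$-set with $u<j\le t$. The value $g(S)$ depends on $z_\delta$ only
if $\delta$ meets $S$. Therefore $\E\,w_Tg(S)=0$ except for the $O(1)$ sets $T$
all of whose edges meet $S$. By~\eqref{eq:joint}, the batch changes the count of
$S$ by an amount with mean $O(\mx c\,p^{j-u})\lesssim\lambda_j^{1/2}$. The
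variance is $O(N\pi_j)=O(\lambda_j)$, so the change is w.v.h.p.\
$\lesssim\lambda_j^{1/2}$.

We reach the last batch with $\mx c\lesssim m^{1/2}$. Say that a gadget
\textit{belongs to} $T$ if the sets $F_i$ are singletons with union $T$. This
has probability at least $\varpi(1-1/k)^k\ge\varpi/4$, so w.v.h.p.\ $\Omega(m)$
gadgets belong to each $T$. Give the first $|c_T|$ of them the state
$w_T\sgn c_T$. The remainder is now zero.

Only $O(1)$ sets $T$ contribute to a given $j$-set $S$ in this last step. Our
selection depends only on the sets $F_i$. So, by~\eqref{eq:joint}, the selected
gadgets affect $S$ independently, each with probability $O(p^{j-u})$. The change
is w.v.h.p.\ $\lesssim m^{1/2}p^{j-u}+1\lesssim\lambda_j^{1/2}$.
\end{proof}

The collection $\calC$ has an error of its own, and Lemma~\ref{lem:corrector}
applies only to errors that are independent of $\calC$. We therefore take two
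collections and let each correct the other. Define $\rho_0=0$ and
$\rho_u=2b_0+2\rho_{u-1}$.

\begin{lemma}\label{lem:induct}
Assume the hypothesis of Theorem~\ref{thm:main}(b), and let $0\le u\le t$. Let
$\tau$ be a typical integer profile and $\calP$ a typical family, with
$|\calP|+\rho_u\le\tau(\emptyset)\le b$. Then some typical family
$\calF\supseteq\calP$ agrees with $\tau$ on all sets of size at most $u$.
\end{lemma}
\begin{proof}
For $u=0$, add independent uniform blocks. For $u\ge1$, independently take two
collections $\calC_1,\calC_2$ from Lemma~\ref{lem:corrector} and the profile
$\gamma$ of $b_0+\rho_{u-1}$ independent uniform blocks. These last blocks only
serve to divide $\tau$ into two integer profiles. By induction, w.v.h.p.\ there
are typical families $\calF_1\supseteq\calP\cup\calC_1$ and
$\calF_2\supseteq\calC_2$ which agree with $\tau-\gamma$ and $\gamma$,
respectively, on sets of size less than $u$. Choose $\calF_i$ as a function of
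$(\calC_i,\gamma)$ alone.

On $u$-sets, $E_1=\tau-\gamma-\calF_1$ and $E_2=\gamma-\calF_2$ are null and of
size $\lesssim\lambda_u^{1/2}$. Moreover $E_1$ is independent of $\calC_2$, and
$E_2$ is independent of $\calC_1$. Use $\calC_2$ to add $E_1$ and $\calC_1$ to
add $E_2$. After these switchings, $\calF_1\cup\calF_2$ is the required family.
\end{proof}

Theorem~\ref{thm:main}(b) follows on taking $u=t$, $\tau=\tau^*$, and for
$\calP$ a family of $\lfloor b-b/L\rfloor$ independent uniform blocks.

\section{Gadgets with many signs}\label{s:signs}

From now on $t=2$ and $M=\lambda/k$, so that $Mv/p\le b\le2Mv/p$. There may be
far fewer blocks than pairs of points, so each gadget must carry many choices.

Fix a maximal matching $\calM$ of $V$. A \textit{wide gadget} consists of a
uniform block $B$ and a \textit{support} $F$, which is a set of edges of $\calM$
split by $B$. The random rule for choosing $F$ may use the set of split edges,
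but nothing else about $B$. For $z\in\{\pm1\}^F$, let $B_z$ agree with $B$
outside these edges, and contain the first or second end of $\delta$ according
to the sign $z_\delta$.

The \textit{nominal profile} of the gadget is four times the average of the
profiles of the blocks $B_z$. It is an integer profile, and its expectation is
that of four uniform blocks. A \textit{signing} is a pair of
$\{0,\pm1\}$-vectors $a,a'$ whose supports partition $F$. It produces the four
blocks $B_{\pm a\pm a'}$. Their profile equals the nominal one on sets of size
at most~$1$, and on pairs exceeds it by $\varDelta_\calM Y$, where
\[
  Y=\off\bigl(aa\tr+a'(a')\tr\bigr).
\]
Indeed, the first ends of distinct $\delta,\delta'\in F$ lie together in
$1+Y_{\delta\delta'}$ of the four blocks, and the other pairs are checked in the
same way. We call $Y$ the \textit{value} of the signing.

Put $\beta=p/8$ and $m=M/L^{C_2}$, where the constant $C_2$ is chosen in
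Section~\ref{s:two}. Let $X\subseteq\calM$ have $n$ edges, with $pn\ge L^2$.
W.v.h.p.\ a uniform block contains at least $0.9pn$ of their first ends. Given
these, it contains each second end with probability at most $1.1p\le0.55$. By
the hypergeometric tail bound,
\begin{equation}\label{eq:split}
 \text{w.v.h.p.\ a uniform block splits at least $pn/3$ edges of $X$.}
\end{equation}

Suppose now that $\beta n\ge L^2$. Draw a binomial number with parameters
$n,\beta$, and choose that many of the split edges of $X$ uniformly. (If there
are too few, take none.) By~\eqref{eq:split} and symmetry, up to a negligible
error in total variation, this selects each edge of $X$ independently with
probability $\beta$.

Let $U,W\subseteq X$ be disjoint and let $1/n\le\alpha\le\beta$. By thinning, we
obtain a support that contains elements of $U$ with probability $\alpha$ and
elements of $W$ with probability $\beta$, all independently, and nothing else.
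An \textit{$\alpha$-batch on $(U,W)$} consists of $N=\lceil mn/\beta\rceil$
independent wide gadgets with such supports.

For a matrix $c$, let $\|c\|_{\mathrm{line}}$ be the greatest Euclidean norm of
a row or column, and define
\[
 \|c\|_\alpha=\frac1n\max\Bigl\{\sqrt{\beta/\alpha}\,\op c,\
   \alpha^{-1/2}\|c\|_{\mathrm{line}},\ \alpha^{-1}\mx c\Bigr\}.
\]
If $\varTheta$ is a diagonal matrix with entries in $[0,4\beta/(m\alpha n)]$,
then
\begin{equation}\label{eq:quad}
   \|c\tr\varTheta c\|_\beta\le4\|c\|_\alpha^2/m .
\end{equation}
This holds because the three norms of $c\tr\varTheta c$ are at most
$\op\varTheta$ times $\op c^2$, $\op c\|c\|_{\mathrm{line}}$ and
$\|c\|_{\mathrm{line}}^2$, respectively.

\begin{lemma}\label{lem:approx}
Let $c$ be a fixed $U\times W$ matrix with $\|c\|_\alpha\le m^{2/3}$. Then an
$\alpha$-batch can w.v.h.p.\ be signed so that its total value $Y$ satisfies
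\[
  \|Y_{UW}-c\|_\alpha+\|Y_{UU}\|_\beta+\|Y_{WW}\|_\beta\lesssim m^{1/2}.
\]
\end{lemma}
\begin{proof}
Treat the gadgets independently, with $a'=0$ and $a=(d,e)$, where $d$ is the
part on $U$ and $e$ is the part on $W$. Let $d$ have independent uniform signs
on $F\cap U$. For $y\in W$ put
\[
  f_y=\frac1{N\alpha\beta}\sum_{x\in U}d_xc_{xy}.
\]
Since $N\alpha\beta\ge m\alpha n$, this is a sum of independent terms of size at
most $m^{-1/3}$ and total variance at most $m^{-2/3}$. Hence w.v.h.p.\
$|f_y|\le1$. For $y\in F\cap W$, independently choose $e_y=\pm1$ with mean
$f_y$, or with mean $0$ if $|f_y|>1$. Then
\[
 \E Y_{UW}=c,\qquad \E Y_{UU}=0,\qquad \E Y_{WW}=\off(c\tr c)/(N\alpha).
\]
By~\eqref{eq:quad}, $\|\E Y_{WW}\|_\beta=O(m^{1/3})$.

W.v.h.p.\ $|d|^2\lesssim\alpha n$ and $|e|^2\lesssim\beta n$. Also
$\op{N\E\,dd\tr}\le N\alpha$ and
$\op{N\E\,ee\tr}\le N\beta+\op{\E Y_{WW}}=O(mn)$. Apply Lemma~\ref{lem:bern} to
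the matrices $de\tr$ and to their entries. W.v.h.p.\ we get
\[
 \op{Y_{UW}-c}\lesssim n\sqrt{m\alpha},\qquad
 \mx{Y_{UW}-c}\lesssim\sqrt{m\alpha n}.
\]
Using $dd\tr$ and $ee\tr$, the same bounds with $\beta$ in place of $\alpha$
hold for $Y_{UU}$ and $Y_{WW}-\E Y_{WW}$. The lemma follows, since
$\|\cdot\|_{\mathrm{line}}\le\op\cdot$ and $\alpha n\ge1$.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $c$ be a fixed integer $U\times W$ matrix with $\|c\|_{1/n}\le K=m^{3/5}$.
Then a $(1/n)$-batch can w.v.h.p.\ be signed so that $Y_{UW}=c$ and
$\|Y_{UU}\|_\beta+\|Y_{WW}\|_\beta\lesssim K$.
\end{lemma}
\begin{proof}
Let $\varGamma_x$ be the set of gadgets with $F\cap U=\{x\}$. Condition on the
sets $F\cap U$. W.v.h.p.\ $h_x=|\varGamma_x|\ge m/(4\beta)$ for all $x\in U$.
For each $y\in W$, w.v.h.p.\ at least $m/8\ge|c_{xy}|$ supports in $\varGamma_x$
contain $y$. Choose a uniform set $I_{xy}$ of $|c_{xy}|$ of these. Up to a
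negligible error, the $I_{xy}$ are independent, and $I_{xy}$ is uniform among
the subsets of $\varGamma_x$ of its size.

In each gadget, give $a$ independent uniform signs on $F\cap U$. If the gadget
is in $I_{xy}$, put $a_y=a_x\sgn c_{xy}$. Give $a'$ independent uniform signs on
the rest of $F$. Then $Y_{UW}=c$.

W.v.h.p.\ each support has size $\lesssim\beta n$, each edge is in $O(mn)$
supports, and each two edges are in $O(m\beta n)$ supports. Lemma~\ref{lem:bern},
applied to the random signs, shows that $Y_{UU}$ and $\off\sum a'(a')\tr$ have
$\|\cdot\|_\beta\lesssim m^{1/2}$.

The rest of $Y_{WW}$ is $\off(Z\tr Z)$. Here $Z$ has a row for each gadget and a
column for each $y\in W$, with entries $\sgn c_{xy}$ on $I_{xy}\times\{y\}$ and
zeros elsewhere. The matrix
$Q=(\E Z)\tr\E Z=c\tr\operatorname{diag}(1/h_x)\,c$ has
$\|Q\|_\beta\le4K^2/m\le K$, by~\eqref{eq:quad}. Next, $Z-\E Z$ is a sum of
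independent matrices, one for each $(x,y)$. Lemma~\ref{lem:bern} applies with
$R^2=K$ and $\sigma^2=nK$, because the covariance matrix of the indicator vector
of $I_{xy}$ has norm at most~$1$. Hence w.v.h.p.\ $\op{Z\tr Z}\lesssim nK$.

Finally, for $y\ne y'$,
\[
  (Z\tr Z)_{yy'}=\sum_{x\in U}\sgn(c_{xy}c_{xy'})\,|I_{xy}\cap I_{xy'}| .
\]
The terms are independent and at most $K$ in size. The sum has mean $Q_{yy'}$
and variance at most $\sum_xK^2/h_x\le\beta nK^2$. So it is w.v.h.p.\ within
$O(L^2K\sqrt{\beta n})$ of $Q_{yy'}$, which bounds the other two norms.
\end{proof}

\begin{lemma}\label{lem:tree}
There is a collection of $O(L^2mv/p)$ independent wide gadgets for $\calM$ with
the following property. Let $c$ be a fixed symmetric integer matrix indexed by
$\calM$, with zero diagonal and $\|c\|_\beta\le m^{2/3}$, where $n=|\calM|$.
Then w.v.h.p.\ there is a signing with total value $c$.
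\end{lemma}
\begin{proof}
Split $\calM$ into nearly equal halves repeatedly, down to single edges. We
treat the sets $X$ in this tree from the root downwards. On reaching $X$, the
remainder $c$ on $X\times X$ will satisfy $\|c\|_\beta\le m^{2/3}$ with $n=|X|$.
Every step uses fresh gadgets, which are independent of the current remainder.

Suppose first that $\beta n\ge L^2$. Let $U_j$ and $W_j$ be the unions of the
left and of the right children at depth $j$ below $X$. Let $c^{(j)}$ be the
$U_j\times W_j$ matrix that keeps the entries of $c$ for pairs first separated
at that depth. It is a direct sum of submatrices of $c$, so
$\|c^{(j)}\|_\beta\le m^{2/3}$. Apply Lemma~\ref{lem:approx} with $\alpha=\beta$
to each of these $O(L)$ matrices. The new remainder has
$\|c\|_\beta\lesssim m^{1/2}$.

Now let $U,W$ be the two halves of $X$. Apply Lemma~\ref{lem:approx} repeatedly
to the $U\times W$ part of the remainder, starting with $\alpha=\beta$ and
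replacing $\alpha$ by $\max\{\alpha/2,1/n\}$ until $\alpha=1/n$ has been used.
Its hypothesis persists, since each change of $\alpha$ at most doubles the norm.
Then Lemma~\ref{lem:exact} makes this part zero. On $U\times U$ and $W\times W$
we are left with $\|c\|_\beta\lesssim m^{3/5}$, where the exponent of $L$ is
absolute. Passing to $U$ or $W$ multiplies this norm by at most~$3$, so it is
again below $m^{2/3}$.

Suppose instead that $\beta n<L^2$, so that $\mx c\le L^2m^{2/3}$. A uniform
block splits at least two edges of $X$ with probability at least $\frac14$. If
$X\ne\calM$, this follows from~\eqref{eq:split}. If $X=\calM$, it follows because
the number of split edges is at most $k$ and has mean at least $k(1-p)$. Take
$\lceil mn/\beta\rceil$ gadgets, each supported on a uniform pair of split edges
of $X$, or on the empty set if there is no such pair. W.v.h.p.\ each pair is the
support of at least $m/(4L^2)\ge\mx c$ gadgets. Each of these can add $0$, $1$
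or $-1$ to the entry of that pair without affecting any other. So the remainder
on $X$ can be made zero, and we stop.

Each level of the tree uses $O(Lmv/p)$ gadgets, and there are $O(L)$ levels.
\end{proof}

\section{The case of strength two}\label{s:two}

Call a symmetric matrix $E$ \textit{small} if $\op E\lesssim M^{1/2}v$ and
$\mx E\lesssim(Mk)^{1/2}$. In particular, $E$ is small if
$\mx E\lesssim M^{1/2}$.

\begin{lemma}\label{lem:wide}
There is a random collection $\calC$ of at most $b_0/4$ wide gadgets,
independent given their matchings, with the following property. For any fixed
small null function $E$ of order $2$, w.v.h.p.\ there is a signing whose profile
exceeds the nominal one by $E$.
\end{lemma}
\begin{proof}
Take the gadgets of Lemma~\ref{lem:tree} for each matching of
Lemma~\ref{lem:decomp}, and choose $C_2$ so that there are at most $b_0/4$ in
all. The matrices $c_i$ of Lemma~\ref{lem:decomp} are small. With
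$n=\lfloor v/2\rfloor$ we have $\beta n=\Theta(k)$ and
$\|c_i\|_{\mathrm{line}}\le\sqrt n\,\mx{c_i}$. So
$\|c_i\|_\beta\lesssim M^{1/2}$, which is below $m^{2/3}$.
\end{proof}

It remains to obtain the correct degrees while keeping the error on pairs small.
For a profile $\tau$, define the symmetric matrix $D(\tau)$, with zero diagonal,
by
\[
 D(\tau)_{xy}=\tau(\{x,y\})-p\,\tau(\{x\})-p\,\tau(\{y\})
   +(2p^2-\pi_2)\,\tau(\emptyset).
\]
Then $D(\tau^*)=0$. If $\tau$ and $\tau'$ agree on sets of size at most $1$,
their difference on pairs is $D(\tau)-D(\tau')$.

For a block $B$ put $\xi=\mathbf1_B-p\mathbf1$. Then $|\xi|^2\le k$, and $D(B)$
differs from $\off(\xi\xi\tr)$ by a constant matrix. Suppose that $\calF$
consists of at most $b$ independent blocks, each containing any point with
probability $O(p)$ and any pair with probability $O(p^2)$.
Lemma~\ref{lem:bern}, applied to the matrices $\xi\xi\tr$ and to their entries,
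shows that
\begin{equation}\label{eq:small}
 \text{if }\ \Bigl\|\sum\E\,\xi\xi\tr\Bigr\|_{\mathrm{op}}\lesssim Mv,\
 \text{ then w.v.h.p.\ $D(\calF)-\E D(\calF)$ is small.}
\end{equation}
A uniform block has $\E D(B)=0$ and $\op{\E\,\xi\xi\tr}\le p$. So $D(\calF)$ is
w.v.h.p.\ small if the blocks are uniform. The same argument applies to the
nominal profile of $\calC$, with $\xi\xi\tr$ replaced by four times its average
over the blocks $B_z$.

\begin{lemma}\label{lem:balance}
Let $b_0\le N\le b$. Let $\eta\in\mathbb Z^V$ have sum $Nk$ and satisfy
$|\eta_x-Np|\le L^2\sqrt{bp}$ for all $x$. Then there is a family $\calF$ of $N$
blocks such that each $x$ has degree $\eta_x$ and $D(\calF)$ is small.
\end{lemma}
\begin{proof}
Put $N_*=\lceil L^{10}/p\rceil$ and take $J$ maximal with $2^{J+1}N_*\le N$.
Begin with $N-(2^{J+1}-1)N_*$ uniform blocks. Then add batches of sizes
$2^JN_*,\ldots,2N_*,N_*$. Write $\eta$ for the degrees still required. We ensure
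that, before a batch of size $N'$,
\begin{equation}\label{eq:range}
   \max\eta-\min\eta\le L^4\sqrt{N'p}.
\end{equation}
This holds w.v.h.p.\ for the first batch, since $2^JN_*\ge b_0/4$.

Suppose that $N'>N_*$. Sort the points by $\eta$, and match the first with the
last, the second with the second last, and so on. A uniform block splits a given
edge with probability $s\in[p,2p]$. Put $f_x=(\eta_x-\eta_{x'})/(N's)$ if $x$ is
matched to $x'$, and $f_x=0$ if $x$ is unmatched. Then
$\mx f\le L^4/\sqrt{N'p}\le1$. To make a block, start with a uniform one. On
each split edge $xx'$, independently choose the end afresh, taking $x$ with
probability $(1+f_x)/2$. For $x\ne y$ we find that
\begin{align*}
 \Prob(x\in B)&=p+\tfrac12sf_x,\\
 \Prob(x,y\in B)&=\pi_2+\frac{s(k-1)}{2(v-2)}\,(f_x+f_y)+O(p^2\mx f^2).
\end{align*}

After $N'$ such blocks, the expected new value of $\eta_x$ is
$\frac12(\eta_x+\eta_{x'})-N'p$, where $x'=x$ if $x$ is unmatched. If $\mu$ is a
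median of $\eta$, the averages $\frac12(\eta_x+\eta_{x'})$ lie between
$\frac12(\min\eta+\mu)$ and $\frac12(\max\eta+\mu)$. The fluctuations are
w.v.h.p.\ $O(L\sqrt{N'p})$, so~\eqref{eq:range} holds for the next batch.

Since $\frac{k-1}{v-2}-p=O(1/v)$, the expectation of $D$ over the batch has
entries
\[
  O\bigl(N'p\mx f/v+N'p^2\mx f^2\bigr)\lesssim M^{1/2}.
\]
This also gives the hypothesis of~\eqref{eq:small}, so the batch w.v.h.p.\ has
small $D$.

Before the last batch, \eqref{eq:range} gives $\eta_x=(1+O(1/L))N_*p$, and so
$0\le\eta_x\le N_*$. List each point $x$ consecutively $\eta_x$ times, and deal
the list cyclically into $N_*$ sets. These are blocks with the required degrees,
and the entries of their matrix $D$ are $O(N_*p)\lesssim1$. There are $O(L)$
batches, so $D(\calF)$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Independently take a family $\calP$ of $b-4b_0$ uniform blocks, the profile
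$\gamma$ of $2b_0$ uniform blocks, and two collections $\calC_1,\calC_2$ from
Lemma~\ref{lem:wide}. For the moment, count the gadgets by their nominal
profiles. W.v.h.p.\ all four profiles have small $D$, and have degrees within
$O(L\sqrt{bp})$ of their means.

By Lemma~\ref{lem:balance}, we can add blocks to $\calP\cup\calC_1$ and to
$\calC_2$ to obtain $\calF_1$ and $\calF_2$ which have small $D$ and agree with
$\tau^*-\gamma$ and $\gamma$, respectively, on sets of size at most $1$. Choose
$\calF_1$ as a function of $(\calP,\calC_1,\gamma)$, and $\calF_2$ as a function
of $(\calC_2,\gamma)$. The errors on pairs are
\[
  E_1=-D(\gamma)-D(\calF_1),\qquad E_2=D(\gamma)-D(\calF_2).
\]
They are small, and they are null because the parameters are admissible and
nominal profiles are integral. Moreover $E_1$ is independent of $\calC_2$, and
$E_2$ is independent of $\calC_1$. By Lemma~\ref{lem:wide}, w.v.h.p.\ we can
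sign $\calC_2$ to add $E_1$ and sign $\calC_1$ to add $E_2$. The resulting
family contains $\calP$ and has profile~$\tau^*$. Since $b-4b_0\ge b-b/L$, this
also proves the assertion about completion.
\end{proof}

\section{Concluding remarks}

We have shown that admissibility suffices for $2$-designs with $k$ proportional
to $v$ as soon as $b$ exceeds Fisher's bound by a power of $\log v$. For every
fixed strength, we have found the exponent of the smallest design for almost all
block sizes. We have not tried to optimise $C$, and our proof does not prevent
blocks from being repeated. We also do not claim that the bounds are sharp for
every $k$; for bounded $k$, Theorem~\ref{thm:known}(1) is stronger.

A family of $b$ blocks carries about $bk\log(v/k)$ bits, while a design must
satisfy $\binom vt$ equations. Apart from logarithms, these quantities balance
at $\lambda=k^{t-1}$. This suggests the following extension of
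Theorem~\ref{thm:main}(a).

\begin{conj}
For each $t\ge3$ there is a constant $C$ such that all admissible parameters
with $k\le v/2$ and $\lambda\ge k^{t-1}(\log v)^C$ are realised by a design.
\end{conj}

\end{document}
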